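# COMPLEX STRUCTURES ON PROJECTIVE THREE-SPACE WITH NON-CONSTANT MEROMORPHIC FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact complex threefold homeomorphic to $\mathbb P^3$ and carrying a non-constant meromorphic function. We prove that either $X\simeq\mathbb P^3$, or $X$ has algebraic dimension one and $H^1(X,\mathcal O_X)\neq0$. In particular, two algebraically independent meromorphic functions force the complex structure to be the standard one, and this is best possible. The same uniqueness theorem holds for the quadric threefold.

## Introduction

Hirzebruch [Hi54] asked which complex structures exist on the manifold underlying $\mathbb P^n$. A Kähler structure is standard, by Hirzebruch–Kodaira [HK57] and Yau [Ya77]. For $n=3$ it suffices that the algebraic dimension $a(X)$ be $3$. This is due to Kollár [Ko91, §5.3], after work of Peternell [Pe85] and Nakamura [Na87a]. Nakamura also obtained uniqueness without assuming $a(X)=3$, under vanishing hypotheses on the cohomology of $\mathcal O_X$ and the hypothesis that a multiple of $-K_X$ moves in a pencil.

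Since 2026 it is known that some hypothesis is needed. The sphere $S^6$ has complex structures of algebraic dimension $1$ ([CA26], [En26]) and $0$ ([Vi26]), and blowing up a point gives exotic structures on $\mathbb P^3$. Another one is constructed in [LLZ26]. To our knowledge the case $a(X)=2$ has remained open. We settle it here.

**Theorem.** *Let $X$ be a compact complex threefold homeomorphic to $\mathbb P^3$ (resp. to the smooth quadric $Q^3$), with $a(X)>0$. Then either $X$ is biholomorphic to $\mathbb P^3$ (resp. $Q^3$), or $a(X)=1$ and $H^1(X,\mathcal O_X)\ne0$.*

Nothing is assumed about the Chern classes or the canonical bundle of $X$.

**Corollary.** *The algebraic dimensions of the complex structures on the manifold underlying $\mathbb P^3$ are exactly $0$, $1$ and $3$.*

The proof has two parts. In sect. 2 we show that on a non-Moishezon threefold every vector bundle satisfies Bogomolov's inequality along the level surfaces of any meromorphic function. This is a relative version of a theorem of Bănică and Le Potier [BL87]. On an exotic $\mathbb P^3$ or $Q^3$ with $a(X)>0$ it forces $H^1(X,\mathcal O_X)\neq0$. In sect. 3 we use the resulting topologically trivial line bundles to construct non-zero classes in $H^3(X,\mathbb Q)$ when $a(X)=2$.

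In the last section we exclude algebraic dimension two on many other manifolds with $b_2=1$, among them all three-dimensional complete intersections with non-zero Euler characteristic. We do not classify the exotic structures with $a(X)\le1$.

## 1. Preliminaries and extension of meromorphic functions

**1.0 Notations**

(1) $X$ is a compact connected complex manifold, and $a(X)$ is the transcendence degree of its field $\mathcal M(X)$ of meromorphic functions. $X$ is *Moishezon* if $a(X)=\dim X$.

(2) The sign $\equiv$ means equality in rational cohomology. For a vector bundle $V$ of rank $\rho$ we put
$$\Delta(V)=2\rho\,c_2(V)-(\rho-1)\,c_1(V)^2 .$$

(3) A *fibration* of $X$ consists of a modification $\sigma:Y\to X$ with $Y$ smooth, and a surjective holomorphic map $f:Y\to B$ with connected fibers $Y_b$ onto a projective manifold. A point of $B$ is *general* (resp. *very general*) if it lies outside one (resp. countably many) proper algebraic subsets.

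(4) A *moving divisor* is the zero divisor of $\varphi-c$, where $\varphi\in\mathcal M(X)$ is non-constant and $c\in\mathbb C$ is general. Resolving $\varphi$ and taking the Stein factorisation gives a fibration over a curve. The class of the moving divisor is a positive multiple of $\sigma_*[Y_b]$.

(5) For $\beta\in H^1(X,\mathcal O_X)$, let $M_\beta$ be the line bundle given by the exponential sequence. These are the line bundles with $c_1=0$ in $H^2(X,\mathbb Z)$, and $M_\beta$ is trivial if and only if $\beta$ comes from $H^1(X,\mathbb Z)$.

**1.1 Proposition.** *Let $f:Y\to B$ be a fibration and $W$ a vector bundle on $Y$. For general $b$ the following holds. If $u\neq0$ and $u'$ are holomorphic sections of $W|Y_b$ and $u'=\varphi u$ with $\varphi\in\mathcal M(Y_b)$, then $\varphi$ is the restriction of a meromorphic function on $Y$.*

**Proof.** Choose an ample line bundle $A$ such that $f_*W\otimes A$ is globally generated, and a basis $s_1,\dots,s_N$ of $H^0(Y,W\otimes f^*A)$. By generic base change, the restrictions of the $s_j$ span $H^0(Y_b,W|Y_b)$ for general $b$. We may assume $N>0$.

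Number the sections so that $s_1,\dots,s_k$ is a maximal subfamily which is linearly independent over $\mathcal M(Y)$. Let $Z\ne Y$ be the zero set of $s_1\wedge\dots\wedge s_k$. By Cramer's rule, each $s_j$ is a combination of $s_1,\dots,s_k$ whose coefficients lie in $\mathcal M(Y)$ and are holomorphic outside $Z$.

A general fiber is smooth and not contained in $Z$. On it we can therefore write
$$u=\sum_{i\le k}\psi_is_i,\qquad u'=\sum_{i\le k}\psi_i's_i,$$
where $\psi_i,\psi'_i\in\mathcal M(Y)$ are holomorphic outside $Z$. Choose $i$ with $\psi_i|Y_b\ne0$. Then $\varphi$ is the restriction of $\psi_i'/\psi_i$. ∎

**1.2 Corollary.** *In (1.1), suppose that $Y$ is not Moishezon. Then for very general $b$ there is no non-zero map $N\to W|Y_b$ with $N$ a big line bundle on $Y_b$.*

**Proof.** Choose a regular value $b$ for which (1.1) holds for all the bundles $W^{\otimes m}$. A non-zero map $N\to W|Y_b$ embeds $N^m$ in $W^{\otimes m}|Y_b$ as a subsheaf. For suitable $m$, quotients of sections of $N^m$ give $\dim Y_b$ meromorphic functions on $Y_b$ with generically independent differentials. They extend to $Y$ by (1.1). Together with functions from $B$ we obtain $\dim Y$ meromorphic functions whose differentials are independent at some point of $Y_b$. Thus $Y$ is Moishezon, a contradiction. ∎

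The next statement is classical, see [Ue75, §12].

**1.3 Corollary.** *Let $f:Y\to B$ be a fibration with $\dim Y=3$ and $a(Y)=\dim B=2$. Then the general fiber is an elliptic curve, and no divisor of $Y$ dominates $B$.*

**Proof.** Apply (1.2) to a line bundle and to its dual. It follows that every line bundle on $Y$ has degree $0$ on the general fiber. This applies to $K_Y$ and to the bundle of any prime divisor. ∎

We shall need two standard facts on blow-ups.

**1.4 Lemma.** *Let $\sigma:Y\to X$ be a composition of blow-ups of threefolds along smooth centers.*

*(1) The kernel of $\sigma_*:H^3(Y,\mathbb Q)\to H^3(X,\mathbb Q)$ is spanned by classes $g_*v$, where $g:F\to Y$ is a desingularisation of an exceptional prime divisor and $v\in H^1(F,\mathbb Q)$. The surfaces $F$ are projective.*

*(2) If $R\neq0$ is an exceptional $\mathbb Q$-divisor, its support contains a compact curve $\ell$ with $R\cdot\ell\ne0$.*

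**Proof.** (1) For a single blow-up this is the usual cohomology formula, and $F$ is $\mathbb P^2$ or a ruled surface. Since $H^1$ is a bimeromorphic invariant, $g_*v$ is the direct image of the corresponding class on the strict transform of $F$ under any further blow-up. The claim follows by induction.

(2) We cut $Y$, locally over $X$, by a smooth surface $T$. If $\sigma(\operatorname{Supp}R)$ contains a curve, take the preimage of a general surface germ transversal to that curve at a general point. Otherwise take a general relatively very ample divisor over a small ball around a point of $\sigma(\operatorname{Supp}R)$. In both cases $R|T$ is non-zero and is supported on compact curves contracted by the generically injective proper map $\sigma|T$. Hence $(R|T)^2<0$ by [BHPV04, III.2.1]. ∎

**1.5 Lemma.** *A compact threefold $X$ has $H^1(X,\mathcal O_X)\neq0$ in each of the following cases:*

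*(1) there is a non-zero effective divisor $D\equiv0$;*

*(2) $b_3(X)=0$ and $\chi(X,\mathcal O_X)\le0$.*

**Proof.** (1) Some $\mathcal O_X(mD)$ with $m>0$ is of the form $M_\beta$, and it is not trivial.

(2) A holomorphic $3$-form $\Omega$ is closed, hence exact. So $\int_X\Omega\wedge\bar\Omega=0$ and $\Omega=0$. By Serre duality $H^3(X,\mathcal O_X)=0$, and therefore $h^1(X,\mathcal O_X)\ge1-\chi(X,\mathcal O_X)\geq1$. ∎

## 2. An inequality for Chern classes

We use two results on a vector bundle $V$ of rank $\rho$ with $\Delta(V)<0$ on a smooth compact surface $S$.

- (Bănică–Le Potier [BL87]) The surface $S$ is projective.
- (Bogomolov, see [HL10, 7.3.3]) There is a subsheaf $V'\subset V$ of rank $s$, with $0<s<\rho$, such that $\xi=\rho\,c_1(V')-s\,c_1(V)$ satisfies $\xi^2>0$ and $\xi\cdot H>0$ for $H$ ample. In particular $\xi$ is big.

**2.1 Theorem.** *Let $X$ be a compact complex manifold which is not Moishezon, and let $\sigma:Y\to X$, $f:Y\to B$ be a fibration whose general fiber $S$ is a surface. Then every vector bundle $V$ on $X$ satisfies*
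$$\Delta(V)\cdot\sigma_*[S]\ge0 .$$

The fibers are allowed to be projective, and no stability is assumed.

**Proof.** Let $\rho$ be the rank of $V$, and put
$$W_s=\sigma^*\big((\Lambda^sV)^{\otimes\rho}\otimes(\det V)^{-s}\big),\qquad 0<s<\rho .$$
All smooth fibers are homologous, so we may choose $S$ such that (1.2) holds for every $W_s$.

If the inequality fails, then $\Delta(\sigma^*V|S)<0$. Hence $S$ is projective and $\sigma^*V|S$ has a subsheaf $V'$ as above. The line bundle
$$N=(\det V')^{\rho}\otimes(\det\sigma^*V|S)^{-s}$$
is big. The inclusion of $V'$ induces a non-zero map $N\to W_s|S$, first outside a finite set and then everywhere by Hartogs' theorem. This contradicts (1.2). ∎

**2.2 Set-up.** Let $X$ be a compact threefold with $b_2(X)=1$ and non-zero cubic form on $H^2(X,\mathbb Q)$. Let $h$ be the generator of $H^2(X,\mathbb Z)$ modulo torsion for which $d=h^3>0$. Define $r\in\mathbb Z$ and $k\in\mathbb Q$ by
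$$c_1(X)\equiv rh,\qquad p_1(X)=c_1(X)^2-2c_2(X)\equiv kh^2 .$$
The numbers $d$ and $k$ depend only on the underlying topological space, and not on its orientation. For $k$ this uses Novikov's theorem [No65]. We have
$$\Delta(T_X)\equiv(r^2-3k)\,h^2,\qquad \chi(X,\mathcal O_X)=\frac{c_1c_2}{24}=\frac{r(r^2-k)\,d}{48}.\tag{$*$}$$

**2.3 Corollary.** *In (2.2), suppose that $X$ is not Moishezon and has a moving divisor $D\not\equiv0$. Then $r^2\le3k$.*

**Proof.** Write $D\equiv th$ with $t\ne0$. The bundle $\mathcal O_X\oplus\mathcal O_X(D)$ has $\Delta=-D^2$. So (2.1) gives $-t^3d\ge0$, that is, $t<0$. Applied to $T_X$, (2.1) gives $(r^2-3k)\,td\ge0$. ∎

## 3. The case of algebraic dimension two

**3.0 Set-up.** Let $X$ be a compact threefold with $a(X)=2$. Apply Hironaka's flattening theorem [Hi75] to an algebraic reduction and normalise. We obtain a modification $\sigma_1:X_1\to X$ with $X_1$ normal, and a map $f_1:X_1\to B$ onto a smooth projective surface all of whose fibers are connected curves.

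Choose a composition $\sigma:Y\to X$ of blow-ups along smooth centers such that the induced map $f:Y\to B$ is holomorphic. Since $f_1$ has no two-dimensional fiber, *every prime divisor of $Y$ which is mapped to a point of $B$ is $\sigma$-exceptional.*

Let $B^\circ\subset B$ be the set of regular values of $f$. By (1.3), the fibers over $B^\circ$ are elliptic curves. For a general member $C$ of a very ample linear system on $B$, the surface $S_C=f^{-1}(C)$ is smooth and connected.

**3.1 Theorem.** *Let $X$ be a compact threefold with $a(X)=2$, $b_1(X)=0$ and $H^1(X,\mathcal O_X)\ne0$. Then $b_3(X)\ne0$.*

We keep these hypotheses throughout the section. They imply $b_1(Y)=b_1(B)=0$ and $H^1(Y,\mathcal O_Y)\neq0$. In particular $\beta\mapsto M_\beta$ is injective on $H^1(Y,\mathcal O_Y)$, and $\operatorname{Pic}(B)$ is finitely generated. The proof needs three lemmas.

**3.2 Lemma.** *There are a class $\alpha\in H^1(Y,\mathcal O_Y)$ and a lattice $\Lambda\subset\mathbb C$ such that, for every $b\in B^\circ$, the map $\lambda\mapsto\lambda\alpha|Y_b$ identifies $\Lambda$ with $H^1(Y_b,\mathbb Z)\subset H^1(Y_b,\mathcal O)$.*

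**Proof.** (a) A line bundle $M$ on $Y$ which is trivial on the fibers over $B^\circ$ is the bundle of a divisor. Indeed $f_*M\neq0$, so $M\otimes f^*A$ has a non-zero section for $A$ sufficiently ample.

By (1.3), every divisor on $Y$ is the sum of a pull-back from $B$ and a combination of the finitely many prime divisors lying over $B\setminus B^\circ$. So only countably many line bundles come from divisors. As there are uncountably many $M_\beta$, some $\alpha\in H^1(Y,\mathcal O_Y)$ restricts non-trivially to some fiber over $B^\circ$.

(b) Locally on $B^\circ$, choose a flat basis $\gamma_1,\gamma_2$ of $H^1(Y_b,\mathbb Z)$. In the line $H^1(Y_b,\mathcal O)$ write
$$\gamma_2=\tau(b)\,\gamma_1,\qquad \alpha|Y_b=t(b)\,\gamma_1 .$$
The functions $\tau$ and $t$ are holomorphic, $\tau$ takes no real value, and $t$ is not identically zero. It suffices to show that both are locally constant, since then $\Lambda=t^{-1}(\mathbb Z+\mathbb Z\tau)$ is independent of $b$. For this it is enough to work along a general very ample curve $C$, because such curves pass through a general point in a general direction.

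On the compact surface $S_C$, the map $H^1(S_C,\mathbb C)\to H^1(S_C,\mathcal O)$ is surjective [BHPV04, IV.2]. Let $\tilde\alpha$ be a preimage of $\alpha|S_C$. It is non-zero on the fibers, so the monodromy over $C\cap B^\circ$ fixes a primitive integral vector.

Take this vector as $\gamma_1$, and choose $\gamma_2$ with $\operatorname{Im}\tau>0$. Then $e^{2\pi i\tau}$ is a single-valued bounded holomorphic function on $C\cap B^\circ$, hence constant. Moreover $\tilde\alpha|Y_b=a_1\gamma_1+a_2\gamma_2$ with locally constant coefficients, so $t=a_1+a_2\tau$ is locally constant as well. These conclusions do not depend on the choice of flat basis. ∎

The classes in the next lemma play the role of the Chern classes of a principal elliptic bundle.

**3.3 Lemma.** *There is an injective $\mathbb Q$-linear map $e:\Lambda_{\mathbb Q}\to\operatorname{Pic}(B)_{\mathbb Q}=\operatorname{NS}(B)_{\mathbb Q}$ such that*
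$$f^*e(\lambda)=M_{\lambda\alpha}\quad\text{in }\operatorname{Pic}(Y)_{\mathbb Q}.$$
*In particular $f^*e(\lambda)\equiv0$.*

**Proof.** For $\lambda\in\Lambda$, the bundle $M_{\lambda\alpha}$ is trivial on the fibers over $B^\circ$. By part (a) of the preceding proof, it equals $\mathcal O_Y(D)$ for a divisor $D\equiv0$.

For a general very ample curve $C$, the divisor $D|S_C$ is supported in fibers and has degree zero on all their components. By Zariski's lemma [BHPV04, III.8.2], it is a rational combination of entire fibers. Since $C$ meets every curve of $B$, we conclude that
$$D=f^*\delta+R,$$
where $\delta$ is a $\mathbb Q$-divisor on $B$ and $R$ lies over finitely many points.

By (3.0), $R$ is $\sigma$-exceptional. As $R\equiv-f^*\delta$, it has degree zero on every curve in its support. Hence $R=0$ by 1.4(2).

Put $e(\lambda)=[\delta]$ on a basis of $\Lambda$ and extend linearly. If $e(\lambda)=0$, then $M_{m\lambda\alpha}$ is trivial for some $m>0$, so $\lambda=0$. ∎

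Fix a basis $\lambda_1,\lambda_2$ of $\Lambda$ whose cup product on the smooth fibers is $1$, and put $e_i=e(\lambda_i)$. For $C\in\operatorname{NS}(B)_{\mathbb Q}$ define
$$\lambda(C)=(e_2\cdot C)\,\lambda_1-(e_1\cdot C)\,\lambda_2 .$$
This is linear in $C$, and $e(\lambda(C))\cdot C=0$.

Now let $C$ be a general very ample curve. For a suitable integer $m>0$, the restriction of $M_{m\lambda(C)\alpha}$ to $S_C$ is the pull-back of a line bundle of degree zero on $C$. Write the latter as $M_\beta$ with $\beta\in H^1(C,\mathcal O_C)$. Then $m\lambda(C)\alpha-f^*\beta$ comes from $H^1(S_C,\mathbb Z)$. Dividing by $m$, we obtain a class
$$u_C\in H^1(S_C,\mathbb Q)\quad\text{with image}\quad\lambda(C)\alpha-\tfrac1m f^*\beta\in H^1(S_C,\mathcal O).$$
Let $z_C\in H^3(Y,\mathbb Q)$ be the Gysin image of $u_C$.

**3.4 Lemma.** *(1) Fix a general very ample curve $C'$. For a general member $C$ of any very ample system,*
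$$z_{C'}\cdot z_C=(C'\cdot C)\,\big[(e_1\cdot C')(e_2\cdot C)-(e_2\cdot C')(e_1\cdot C)\big].$$

*(2) Let $g:F\to Y$ and $v$ be as in 1.4(1). There are a class $N\in\operatorname{NS}(B)_{\mathbb Q}$ with $N\cdot e_1=N\cdot e_2=0$ and a real-valued linear form $l$ on $\operatorname{NS}(B)_{\mathbb Q}$ such that*
$$g_*v\cdot z_C=(N\cdot C)\,l(C)$$
*for a general member $C$ of any very ample system.*

**Proof.** Let $g:F\to Y$ be any holomorphic map from a smooth compact surface, and let $v\in H^1(F,\mathbb Q)$. By Bertini's theorem, $g$ is transversal to $S_C$ for general $C$. With $Z=g^{-1}(S_C)$ we then have
$$g_*v\cdot z_C=\int_Z v\cup g^*u_C .$$

(1) Take $F=S_{C'}$ and $v=u_{C'}$. Then $Z$ consists of $C'\cdot C$ smooth fibers. On each of them, $u_{C'}$ and $u_C$ restrict to the classes corresponding to $\lambda(C')$ and $\lambda(C)$ under (3.2). Their cup product is the expression in brackets.

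(2) By (1.3), the map $\varphi=f\circ g$ is not surjective. If it is constant, then $Z$ is empty and we take $N=0$.

Otherwise let $N=\varphi(F)$, and let $G$ be the fiber of $\varphi$ over a general point of $N$. For every divisor class $\delta$ on $B$ we have $\varphi^*\delta\equiv(\delta\cdot N)\,G$. Since $F$ is projective, $G\not\equiv0$. So (3.3) gives $e_1\cdot N=e_2\cdot N=0$.

Again because $F$ is projective, $H^1(F,\mathbb R)\to H^1(F,\mathcal O_F)$ is bijective. Let $w(C)\in H^1(F,\mathbb R)$ correspond to $\lambda(C)\,g^*\alpha$. It depends linearly on $C$. Each component of the smooth curve $Z$ is mapped to a point of $C$, so $g^*u_C$ and $w(C)$ have the same image in $H^1(Z,\mathcal O_Z)$. Hence they agree in $H^1(Z,\mathbb R)$, and
$$g_*v\cdot z_C=\int_Zv\cup w(C)=(N\cdot C)\int_Gv\cup w(C).$$
The last integral is the required form $l(C)$. ∎

**Proof of 3.1.** Let $P\subset\operatorname{NS}(B)_{\mathbb Q}$ be the plane spanned by $e_1,e_2$. By the Hodge index theorem, $P$ is not totally isotropic. Choose $p\in P$ not orthogonal to $P$, and put
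$$p'=(e_2\cdot p)\,e_1-(e_1\cdot p)\,e_2 .$$
Both $p$ and $p'$ are non-zero. We can therefore fix a general very ample curve $C'$ with $(C'\cdot p)(C'\cdot p')\ne0$.

Suppose $b_3(X)=0$. By 1.4(1), $z_{C'}$ is a finite sum of classes $g_{j*}v_j$. Then (3.4) gives
$$(C'\cdot C)\big[(e_1\cdot C')(e_2\cdot C)-(e_2\cdot C')(e_1\cdot C)\big]=\sum_j(N_j\cdot C)\,l_j(C)$$
for all very ample classes $C$, with every $N_j$ orthogonal to $P$.

Both sides are quadratic forms in $C$, and the ample cone is open. So the identity holds on all of $\operatorname{NS}(B)_{\mathbb Q}$. At $C=p$ the right-hand side vanishes, while the left-hand side equals $(C'\cdot p)(C'\cdot p')\ne0$. This is a contradiction. ∎

## 4. The Main Theorem and Examples

**4.1 Proposition.** *Let $X$ be a non-Moishezon compact threefold homeomorphic to $\mathbb P^3$ or $Q^3$, and let $D$ be a moving divisor. Then $D\equiv0$ or $\chi(X,\mathcal O_X)=0$.*

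**Proof.** Suppose $D\not\equiv0$, so that $r^2\le3k$ by (2.3). Recall that $c_1(X)$ reduces to $w_2(X)$ modulo $2$.

For $\mathbb P^3$ we have $k=4$ and $r$ is even, so $r\in\{0,\pm2\}$. For $Q^3$ we have $k=1$ and $r$ is odd, so $r=\pm1$. In all cases $r(r^2-k)=0$, and $(*)$ gives $\chi(X,\mathcal O_X)=0$. ∎

**4.2 Theorem.** *Let $X$ be a compact complex threefold homeomorphic to $\mathbb P^3$ (resp. $Q^3$), with $a(X)>0$. Then either $X\simeq\mathbb P^3$ (resp. $X\simeq Q^3$), or $a(X)=1$ and $H^1(X,\mathcal O_X)\ne0$.*

**Proof.** A Moishezon threefold homeomorphic to $\mathbb P^3$ or $Q^3$ is biholomorphic to it, by [Ko91, §5.3] together with [Na87a] and [Na87b]. So assume $a(X)\in\{1,2\}$.

Then $X$ has a moving divisor, and $b_1(X)=b_3(X)=0$. By (4.1) and (1.5) we get $H^1(X,\mathcal O_X)\ne0$. Now (3.1) excludes $a(X)=2$. ∎

**4.3 Example.** Let $\Sigma$ be a complex threefold diffeomorphic to $S^6$, and let $X$ be its blow-up at a point. Then $X$ is diffeomorphic to $\mathbb P^3$ and $a(X)=a(\Sigma)$.

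The sphere of [CA26], [En26] gives $a(X)=1$, so the second alternative in (4.2) does occur. The spheres of [Vi26] give $a(X)=0$. Together with (4.2), this proves the Corollary of the introduction.

**4.4 Example.** The hypothesis $b_1(X)=0$ in (3.1) is necessary. The Hopf threefold $(\mathbb C^3\setminus\{0\})/\langle z\mapsto2z\rangle$ has $a(X)=2$, $H^1(X,\mathcal O_X)\neq0$ and $b_3(X)=0$.

## 5. On other threefolds with $b_2(X)=1$

When $k<0$ and $X$ is not Moishezon, (2.3) says that all moving divisors are homologically trivial. This situation is handled by the following argument of Campana, Demailly and Peternell [CDP98, 2.2 and 2.3 of the arXiv version]. They assume $b_2(X)=0$, so we give the proof in the form we need. Their result for algebraic dimension one is now known to be incorrect (see [En26], [Pe26]) and is not used.

**5.1 Proposition.** *Let $X$ be a compact threefold with $a(X)=2$, all of whose moving divisors satisfy $D\equiv0$. Then $\chi(X,V)=0$ for every vector bundle $V$.*

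**Proof.** Let $\sigma_1$ and $f_1$ be as in (3.0), let $A$ be very ample on $B$, and let $C\in|A|$ be general. Then $\sigma_{1*}f_1^*C$ is a moving divisor. Let $L$ be its line bundle. We have $\sigma_1^*L=f_1^*A\otimes\mathcal O(Z)$ with $Z$ effective and exceptional.

We claim that $H^q(X,V\otimes L^m)=0$ for $q\ge2$ and $m\gg0$. The ideal sheaf $\mathcal I_m=\sigma_{1*}\mathcal O(-mZ)$ defines a subspace of dimension at most one. Hence
$$H^q(X,V\otimes L^m\otimes\mathcal I_m)\longrightarrow H^q(X,V\otimes L^m)$$
is surjective. Its composition with the pull-back to $X_1$ factors through $H^q(X_1,\sigma_1^*V\otimes f_1^*A^m)$. This group vanishes for $m\gg0$, by the Leray spectral sequence and Serre's theorem, because the fibers of $f_1$ are curves. The pull-back to $X_1$ is injective, since the pull-back to a desingularisation of $X_1$ is bijective. This proves the claim.

By Serre duality we also have $H^q(X,V\otimes L^{-m})=0$ for $q\le1$ and $m\gg0$.

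Since $L\equiv0$, all sufficiently divisible powers of $L$ are of the form $M_\beta$. So for each $q$ the analytic set
$$\{\beta\in H^1(X,\mathcal O_X)\ ;\ H^q(X,V\otimes M_\beta)\ne0\}$$
is a proper subset. For $\beta$ outside these four sets, $\chi(X,V)=\chi(X,V\otimes M_\beta)=0$. ∎

**5.2 Theorem.** *Let $X$ be as in (2.2), with $k<0$ and $\chi_{\rm top}(X)\ne0$. If $a(X)>0$, then either $X$ is Moishezon, or $a(X)=1$ and $H^1(X,\mathcal O_X)\ne0$.*

**Proof.** Suppose $X$ is not Moishezon. By (2.3), every moving divisor satisfies $D\equiv0$, so $H^1(X,\mathcal O_X)\ne0$ by (1.5). If $a(X)=2$, then (5.1) gives
$$\chi_{\rm top}(X)=\sum_p(-1)^p\chi(X,\Omega^p_X)=0,$$
contrary to our assumption. ∎

**5.3 Corollary.** *Let $X_0$ be a simply connected projective threefold with $b_2(X_0)=1$ and $\chi_{\rm top}(X_0)\neq0$. Suppose that $X_0$ is Fano, or has trivial canonical bundle, or is a complete intersection in a projective space. Then no compact complex threefold homeomorphic to $X_0$ has algebraic dimension two.*

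**Proof.** The cases $\mathbb P^3$ and $Q^3$ are covered by (4.2). In all other cases we check that $k<0$ and apply (5.2).

- A Fano threefold of index $r$ and degree $d$ has $kd=r^2d-48/r$. This is negative for $r=2$, where $d\le5$, and for $r=1$, where $d\le22$ [IP99].
- If $K_{X_0}$ is trivial, then $kd=-2c_2(X_0)\cdot h<0$ by Yau's theorem [Ya77], since $X_0$ is not covered by a torus.
- A complete intersection of degrees $d_1,\dots,d_s\ge2$ has $k=4+s-\sum d_j^2$. This is negative except for $\mathbb P^3$ and $Q^3$. ∎

## References

[BHPV04] Barth, W.; Hulek, K.; Peters, C.; Van de Ven, A.: Compact complex surfaces. Second edition, Springer 2004

[BL87] Bănică, C.; Le Potier, J.: Sur l'existence des fibrés vectoriels holomorphes sur les surfaces non-algébriques. J. reine angew. Math. **378**, 1–31 (1987)

[CA26] Claude; Alpöge, L.: The $(3,4,\infty)$ modular family of 2-tori, completed at its three special points, is a complex structure on $S^6$. Preprint (2026)

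[CDP98] Campana, F.; Demailly, J.-P.; Peternell, T.: The algebraic dimension of compact complex threefolds with vanishing second Betti number. Compositio Math. **112**, 77–91 (1998); arXiv version of July 1996

[En26] Engel, P.: Complex structures on $S^6$. arXiv:2609.38442

[Hi54] Hirzebruch, F.: Some problems on differentiable and complex manifolds. Ann. of Math. **60**, 213–236 (1954)

[Hi75] Hironaka, H.: Flattening theorem in complex-analytic geometry. Amer. J. Math. **97**, 503–547 (1975)

[HK57] Hirzebruch, F.; Kodaira, K.: On the complex projective spaces. J. Math. Pures Appl. **36**, 201–216 (1957)

[HL10] Huybrechts, D.; Lehn, M.: The geometry of moduli spaces of sheaves. Second edition, Cambridge Univ. Press 2010

[IP99] Iskovskikh, V.A.; Prokhorov, Yu.G.: Fano varieties. Encyclopaedia Math. Sci. 47, Springer 1999

[Ko91] Kollár, J.: Flips, flops, minimal models, etc. Surveys in Differential Geometry **1**, 113–199 (1991)

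[LLZ26] Liang, R.; Liu, C.; Zhang, Y.: Remarks on the complex structures on $\mathbb P^3$ and $S^2\times S^4$. arXiv:2608.29651

[Na87a] Nakamura, I.: Moishezon threefolds homeomorphic to $\mathbb P^3$. J. Math. Soc. Japan **39**, 521–535 (1987)

[Na87b] Nakamura, I.: Threefolds homeomorphic to a hyperquadric in $\mathbb P^4$. In: Algebraic geometry and commutative algebra in honor of M. Nagata, Kinokuniya 1987

[No65] Novikov, S.P.: Topological invariance of rational Pontrjagin classes. Soviet Math. Dokl. **6**, 921–923 (1965)

[Pe85] Peternell, T.: A rigidity theorem for $\mathbb P_3(\mathbb C)$. Manuscripta Math. **50**, 397–428 (1985)

[Pe26] Peternell, T.: Some remarks on the 6-dimensional sphere. arXiv:2612.39073

[Ue75] Ueno, K.: Classification theory of algebraic varieties and compact complex spaces. Lecture Notes in Math. 439, Springer 1975

[Vi26] Viaclovsky, J.: K3 surfaces and the six-sphere. arXiv:2612.35660

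[Ya77] Yau, S.-T.: Calabi's conjecture and some new results in algebraic geometry. Proc. Nat. Acad. Sci. USA **74**, 1798–1799 (1977)
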